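\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\nxt}{\operatorname{next}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\stp}{\operatorname{st}}

\begin{document}
\title{Pointer Forests for Directed Shortest Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study exact single-source shortest paths in directed graphs with $n$ vertices, $m$ edges, and nonnegative real weights that can only be added and compared. We give a deterministic algorithm with running time $O(n+m\log\sigma+m(\log\log n)^2)$, where $\sigma\le m$ is the number of intervals $[a,na]$ needed to cover the positive weights. The term $m\log\sigma$ is a preprocessing cost, so for arbitrary weights every further source takes $O(n+m(\log\log n)^2)$ time. This improves the $O(n+m\sqrt{\log n}(\log\log n)^{1/4})$ bound of Hu and Song~\cite{hs26} whenever $\sigma\le 2^{O(\sqrt{\log n})}$, and on all weights once there are $\sqrt{\log n}$ sources. It does not improve their worst case for a single source.
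\end{abstract}

\section{Introduction}

In the single-source shortest-path (SSSP) problem, the input is a graph with $n$ vertices and $m$ weighted edges, and the output is the distance from a source to each vertex. As in Hu and Song~\cite{hs26}, our graphs are directed, our weights are nonnegative reals, and we work in the comparison-addition model~\cite{pr05}.

The relevant earlier bounds are as follows, where $r$ is the ratio of the largest to the smallest positive weight.
\begin{itemize}
\item Dijkstra's algorithm~\cite{dij59} takes $O(m+n\log n)$ time with Fibonacci heaps~\cite{ft87}.

\item On the word RAM, where the bits of integer weights are available, Thorup gave a linear bound for undirected graphs~\cite{tho99} and an $O(m+n\log\log n)$ bound for directed graphs~\cite{tho04}. Hagerup~\cite{hag00} adapted the component hierarchy of~\cite{tho99} to directed graphs. Orlin and V\'egh~\cite{ov23} obtained linear time per source after $O(m\sqrt n\log n)$ preprocessing.

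\item For undirected graphs with real weights, Pettie and Ramachandran~\cite{pr05} proved the bound $O(m\alpha(m,n)+n\log\log r)$. Bounds independent of $r$ were given in~\cite{dmsy23,kr26}, and Gholami and Hajiaghayi~\cite{gh26} recently reached $O(m+n\log\log\log n)$ expected time.

\item For directed graphs with real weights, Duan et al.\ obtained $O(m\log^{2/3}n)$~\cite{dmmsy25} and then $O(m\sqrt{\log n\log\log n})$ on sparse graphs~\cite{dmsy26}. Hu and Song~\cite{hs26} and Grishin and Zabokritskiy~\cite{gz26} lowered the exponent of $\log\log n$ to $1/4$, and Cai~\cite{cai26} lowered it to $1/4+o(1)$. We know of no better bound for sparse graphs in this model, even when $r$ is polynomial in $n$. When all $n$ sources are wanted, Pettie~\cite{pet04} spends $O(m+n\log\log n)$ time per source.
\end{itemize}

\begin{table}[htbp]
\centering\footnotesize
\caption{SSSP bounds in the comparison-addition model, without big-$O$ and without the additive $n$. In the Graph column, D is directed and U is undirected. The bound of~\cite{gh26} holds in expectation, and the others are deterministic.}
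\begin{tabular}{llll}
\toprule
Year & Reference & Graph & Running time\\
\midrule
1987 & \cite{ft87} & D & $m+n\log n$\\
2005 & \cite{pr05} & U & $m\alpha(m,n)+\min\{n\log n,n\log\log r\}$\\
2025 & \cite{dmmsy25} & D & $m\log^{2/3}n$\\
2026 & \cite{dmsy26} & D & $m\sqrt{\log n}+\sqrt{mn\log n\log\log n}$\\
2026 & \cite{hs26}, and \cite{gz26} for $m=\Theta(n)$ & D & $m\sqrt{\log n}(\log\log n)^{1/4}$\\
2026 & \cite{gh26} & U & $m+n\log\log\log n$\\
2026 & Theorem~\ref{thm:informal}, first source & D & $m\log\sigma+m(\log\log n)^2$\\
2026 & Theorem~\ref{thm:informal}, each further source & D & $m(\log\log n)^2$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Our Results}

Let $\sigma$ be the least positive number of intervals $[a,na]$ that together contain all positive weights. It is at most $m$, at most $1+\log r/\log n$, and at most the number of distinct binary exponents among the weights.

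\begin{theorem}[Informal version of Theorem~\ref{thm:formal}]
\label{thm:informal}
Directed SSSP with nonnegative real weights can be solved deterministically in the comparison-addition model in time
\[
O(n+m\log\sigma+m(\log\log n)^2).
\]
Each further source in the same graph takes $O(n+m(\log\log n)^2)$ time.
\end{theorem}

The theorem has three consequences.
\begin{itemize}
\item If $r\le 2^{\operatorname{polylog}n}$, the time is $O(n+m(\log\log n)^2)$. The cost per edge is then exponentially smaller than in~\cite{hs26,gz26,cai26}.
\item The cost per edge is $o(\sqrt{\log n})$ for all $r\le 2^{2^{o(\sqrt{\log n})}}$, and more generally whenever $\sigma\le2^{o(\sqrt{\log n})}$.
\item For arbitrary real weights, $q$ sources take $O(m\log n+q(n+m(\log\log n)^2))$ time.
\end{itemize}

One would like to remove the term $m\log\sigma$, and we have not been able to do so. For a single source and $\log\sigma=\Omega(\sqrt{\log n}(\log\log n)^{1/4})$, the bound of~\cite{hs26} remains the best. Interleaving the two algorithms gives the smaller of the two bounds on every input. Our preprocessing itself cannot be made faster: on a bidirected star whose weights take $\sigma$ widely separated values, it sorts the leaves by weight.

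The algorithm starts from the fact that a vertex whose outgoing edges all weigh at least $\Delta$ needs to be placed in the distance order only to within $\Delta$. Every other vertex points along a light edge. Following pointers from a tentative label, we find a vertex of the first kind, a short cycle, or about $\log n$ vertices that will be settled at nearly the same time. The first two outcomes simplify the graph permanently. In the third, those vertices share the cost of locating the label. The algorithms of~\cite{dmsy26,hs26} form such groups by new local searches at each level of a recursion. We keep the groups in a dynamic forest and bound the number of changes to it.

Several ingredients are borrowed. Settling by the lightest outgoing edge appears in~\cite{cmms98}, contraction of pointer cycles in~\cite{edm67}, and sharing a search cost within a connected group in~\cite{dlx18,dmsy26}. Solid and dashed arcs come from~\cite{st83}, and our potential function imitates the analysis of path compression~\cite{tvl84}. The reduction to one weight scale uses the hierarchy of strong components~\cite{tar83,hag00,pet04} and the idea of discarding edges after an approximate solution~\cite{tar85}.

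\section{Preliminaries}

We fix notation, describe the model, and list the tools that we use without proof.

\paragraph{Graphs and distances.}
The input is $G=(V,E)$ with weights $w:E\to\mathbb R_{\ge0}$ and $n\ge2$. After deleting loops and all but the lightest of any parallel edges, $m\le n^2$. We write $\dist(u,v)$ for distances. When $d$ denotes the distances being computed, an edge $(u,v)$ is \emph{tight} if $d(u)+w(u,v)=d(v)<\infty$.

\paragraph{Logarithms.}
We write $\lg$ for the binary logarithm. Logarithms inside asymptotic bounds are taken to be at least $1$. Tuples are compared lexicographically.

\paragraph{Computational model.}
Adding or comparing two reals takes constant time, and no other access to them is allowed. As in~\cite{hs26}, ordinary word operations are allowed on $O(\log n)$-bit integer metadata. A difference of reals is stored as a pair of sums. Multiplying a real by $2^j$ takes $j$ additions.

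\paragraph{Standard tools.}
We use linear-time selection and linear-time computation of strong components in topological order. A van Emde Boas queue on the integers $1,\dots,p$ is initialized in $O(p)$ time and supports insertion, deletion, and minimum in $O(\log\log p)$ time~\cite{veb77}. Gabow's \emph{split-findmin} structure~\cite{gab85} maintains a partition of a list of $p$ real keys into intervals. It supports splitting an interval, decreasing a key, and reporting the minimum of an interval, and $p'$ such operations take $O((p+p')\alpha(p))$ time, where $\alpha$ is the inverse Ackermann function.

\section{Proof of Theorem~\ref{thm:informal}}

Section~\ref{sec:instances} defines instances whose weights lie on one polynomial scale. Sections~\ref{sec:blobs} and~\ref{sec:settle} show how to settle their vertices, provided that each vertex is committed at a suitable time. Sections~\ref{sec:forest} and~\ref{sec:activate} describe the forest that chooses these times. Sections~\ref{sec:updates} and~\ref{sec:links} count its operations, and Section~\ref{sec:implement} implements them. Sections~\ref{sec:tree} and~\ref{sec:reduce} reduce arbitrary weights to one scale.

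\subsection{One-scale instances}
\label{sec:instances}

Most of the work concerns the following special case. It allows arbitrarily light edges, as long as they form no cycle.

\begin{definition}[One-scale instance]
\label{def:instance}
A \emph{one-scale instance} consists of a strongly connected multigraph with $1\le M\le n^2$ edges, a real unit $\theta>0$, and initial labels $y(v)\in\mathbb R_{\ge0}\cup\{\infty\}$, not all infinite. Every weight is at most $n^{14}\theta$, and the edges lighter than $\theta$ form an acyclic subgraph. The task is to compute $d(v):=\min_u(y(u)+\dist(u,v))$ for all $v$.
\end{definition}

If $M\le\lg n$, Dijkstra's algorithm takes $O(M\log\log n)$ time, so assume $M>\lg n$. Replace each vertex by a zero-weight path of ports, one for each incoming edge followed by one for each outgoing edge. Put its initial label on the first port and read its distance from the last. The graph now has $N:=2M$ vertices, all degrees are at most two in each direction, and the light edges remain acyclic.

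We measure lengths in units of $\theta$ and distances from the origin $\min_v y(v)$. Thus $0\le d(v)\le n^{16}$. Let $k$ be the least power of two that is at least $\max\{k_0,\lg n\}$, where $k_0\ge2^{10}$ is a sufficiently large absolute constant. Set
\[
K:=k^3,\qquad L:=\min\{i:K^i>n^{16}\}\le k.
\]
The algorithm keeps tentative labels $\lambda(v)\ge d(v)$, initially $y(v)$, and an integer \emph{time} $\tau$, initially $0$.

\subsection{Blobs, ranks, and stamps}
\label{sec:blobs}

The rank of a vertex will tell us how coarsely it may be placed in time. A light edge can be treated as heavy if its head is placed at least as coarsely.

\begin{definition}[Blobs]
\label{def:blobs}
Each vertex is first \emph{active}, then \emph{committed}, and then \emph{settled}. The active vertices are partitioned into \emph{blobs}, initially singletons. An \emph{exit} of a blob is an edge from it to an unsettled vertex outside it. Each edge has a \emph{rank} $\kappa(e)$, initially the least $i\ge0$ with $w(e)<K^{i+1}$.

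The rank $s(X)$ of a blob $X$ is the least rank of an exit, or $L$ if there is none. We put $s(v):=s(X)$ for $v\in X$. One exit of rank $s(X)$ is the \emph{pointer} of $X$. It is replaced only when it is raised or stops being an exit. There are three operations.
\begin{itemize}
\item \emph{Raise} an exit: if its head has a larger rank, give the exit that rank.
\item \emph{Merge} blobs of equal rank whose pointers form a cycle and whose total size is less than $k$.
\item \emph{Commit} a blob: its vertices become committed, their ranks are frozen, and all exits of other blobs that enter it are raised.
\end{itemize}
Every vertex also has an integer \emph{stamp} $\stp(v)$. The initial stamps are distinct and decrease along every edge lighter than $1$. Whenever the rank of a blob increases, its vertices receive one common new stamp, larger than all earlier stamps. A \emph{batch} is a maximal set of vertices with the same stamp.
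\end{definition}

A batch lies inside one blob until it is committed. Ranks and stamps order the edges that are light for their tails.

\begin{lemma}[Blob invariants]
\label{lem:blobs}
The following hold at all times.
\begin{itemize}
\item[(a)] Ranks never decrease. From any vertex of a blob of rank $s$, every other vertex of the blob and the head of its pointer are within distance $kK^{s+1}$.
\item[(b)] If $u$ and $v$ are unsettled and $w(u,v)<K^{s(u)}$, then $(s(u),-\stp(u))\le(s(v),-\stp(v))$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
Exits only disappear or gain rank, and a merge joins blobs of equal rank. Every edge satisfies $w(e)<K^{\kappa(e)+1}$. By induction on merges, a blob of rank $s$ has fewer than $k$ vertices and is strongly connected by edges lighter than $K^{s+1}$.

{\bf Proof of Part (b).}
Initially such an edge is lighter than $1$ and $s(u)=0$, so the choice of stamps gives the claim. An increase of $s(v)$ alone preserves it. Suppose that the blob of $u$ increases its rank to $s$, and let $e=(u,v)$ have $w(e)<K^s$. If $v$ is in the same blob, the two pairs are equal. Otherwise $e$ is an exit and $\kappa(e)\ge s\ge1$. Its initial rank was below $s$, so it has been raised, and $s(v)\ge\kappa(e)\ge s$. The stamp of $v$ is older than the new stamp of $u$.
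\end{proof}

\subsection{Settling committed vertices}
\label{sec:settle}

A committed vertex of rank $s$ is settled at the first multiple of $K^s$ after its distance. Write $\nxt_s(x)$ for the least multiple of $K^s$ that is strictly greater than $x$.

\begin{definition}[Batch queue]
\label{def:queue}
Consider a batch with rank $s$ and stamp $z$ that was committed at time $\tau_0$. Let $x$ be the least label of its unsettled vertices. If $x\le\tau_0+4K^{s+3}$, the batch is queued with key $(\nxt_s(x),s,-z)$. The first coordinate is the \emph{time} of the key. To \emph{process} the batch at time $\tau$, repeatedly settle its unsettled vertex of least label and relax the outgoing edges of that vertex, as long as this label is below $\tau$.
\end{definition}

Algorithm~\ref{alg:main} is the main loop. Its appointments and clusters are defined in Section~\ref{sec:forest}. For now we use only two properties, which Lemmas~\ref{lem:forest} and~\ref{lem:activate} establish.
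\begin{itemize}
\item[(T1)] Between operations, every active vertex has $\lambda(v)>\tau$.
\item[(T2)] If a blob of rank $s$ is committed at time $\tau$, its vertices have $d(v)\le\tau+4K^{s+3}$.
\end{itemize}

\begin{algorithm}[ht]
\caption{The one-scale solver}
\label{alg:main}
\begin{algorithmic}[1]
\Procedure{OneScale}{} \Comment{Lemma~\ref{lem:onescale}}
\State Create the blobs and the forest, apply the initial labels, and book all clusters.
\While{some vertex is unsettled}
\State $\tau\gets$ the earliest time of a queued batch or an appointment.
\State {\bf Step 1.} Rebook every cluster with appointment $(\tau,0)$.
\State {\bf Step 2.} While the least key has time $\tau$, process its batch.
\State {\bf Step 3.} While some appointment has time $\tau$, activate a cluster whose appointment $(\tau,\ell)$ has the largest $\ell$.
\EndWhile
\EndProcedure
\end{algorithmic}
\end{algorithm}

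\begin{lemma}[Exact settlement]
\label{lem:settle}
Assume (T1) and (T2).
\begin{itemize}
\item[(a)] Every vertex is settled with $\lambda(v)=d(v)$. No batch receives a key below one that has been processed.
\item[(b)] During Step 3, every unsettled vertex has $\nxt_{s(v)}(d(v))>\tau$. In particular, if $K^{s(v)}$ divides $\tau$, then $d(v)\ge\tau$.
\end{itemize}
\end{lemma}
\begin{proof}
For an unsettled $v$, define
\[
\pi(v):=(\nxt_{s(v)}(d(v)),\,s(v),\,-\stp(v)).
\]
It never decreases over time, because the stamp changes only when the rank increases.

It also does not decrease along a tight edge $(u,v)$ with unsettled ends. If $w(u,v)\ge K^{s(u)}$, then $d(v)\ge\nxt_{s(u)}(d(u))$, so the first coordinate increases. Otherwise Lemma~\ref{lem:blobs}-(b) orders the last two coordinates. It also makes $\nxt_{s(v)}(d(v))$ a multiple of $K^{s(u)}$ that exceeds $d(u)$, which orders the first.

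Assume inductively that all settled labels are exact. For an unsettled $v$, take a shortest path to $v$ and let $v^*$ be the first vertex of its longest unsettled suffix. Then $\lambda(v^*)=d(v^*)\le d(v)$ and $\pi(v^*)\le\pi(v)$. If $v^*$ is active, (T1) gives $d(v)>\tau$. If $v^*$ is committed, (T2) shows that its batch is queued with a key at most $\pi(v^*)$.

{\bf Proof of Part (a).}
When we start to process a batch with key $(\tau,s,-z)$, the last observation gives $\pi(v)\ge(\tau,s,-z)$ for every unsettled $v$. This inequality persists, and it bounds all later keys from below. Suppose we now settle $v$. Since $d(v)\le\lambda(v)<\tau$, we have $\pi(v)\le(\tau,s,-z)$. Hence $\pi(v^*)=\pi(v)$, and $v^*$ is in the same batch. By the choice of $v$, $\lambda(v)\le\lambda(v^*)\le d(v)$.

{\bf Proof of Part (b).}
After Step 2 all keys have time greater than $\tau$. By (T1), the same is true for batches committed in Step 3. The observation about $v^*$ gives the claim.
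\end{proof}

\subsection{The pointer forest}
\label{sec:forest}

It remains to commit every blob before its labels are due, but not much earlier. We arrange that a label is watched together with the labels that follow the same pointers.

\begin{definition}[Arcs, offers, and clusters]
\label{def:forest}
Each blob has a \emph{top} vertex. Its other vertices have \emph{inner arcs}, which form a tree directed toward the top. If the head of the pointer is active, the top has an \emph{outer arc} to that head, with the rank of the blob. In a merge, one outer arc on the cycle is deleted and its tail becomes the new top. The other outer arcs on the cycle become inner and keep their ranks. An arc of rank $s$ has \emph{length} $K^{s+2}$.

Every arc is \emph{solid} or \emph{dashed}. The solid arcs form a forest whose trees are the \emph{clusters}. The \emph{root} of a cluster is its vertex with no outgoing solid arc, and the dashed arc leaving the root, if any, is the \emph{root arc}. Let $\dep(v)$ be the length of the path from $v$ to its root. The \emph{weight} of a cluster is the total size of the blobs whose tops it contains.

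An active vertex may hold a real \emph{offer}. The \emph{inputs} of $v$ are its offer and its incoming solid arcs. Let $\mu(v)$ be the least value of an input of $v$, where an offer is its own value and an arc $a=(u,v)$ has value
\[
\val(a):=\mu(u)+\text{the length of }a.
\]
An offer at $v$, or a solid or dashed arc into $v$, is \emph{slack} if its value $x$ satisfies
\[
x-\tau\ge(1+1/K)(\mu(v)-\tau).
\]
\end{definition}

By Lemma~\ref{lem:blobs}-(a), the length of an arc is at least the distance from its tail to its head. Different arcs come from different edges with the same head, so at most two arcs enter a vertex. The rank of an arc is at most that of the blob containing its tail.

Initially all arcs are dashed and every offer is $K^L$. The forest then follows four rules.
\begin{itemize}
\item \emph{Arcs.} When a pointer or its rank changes, the outer arc is replaced. New arcs are dashed. Committed vertices leave the forest with their arcs. Before a solid arc is deleted, we set the offer of its head $v$ to $\mu(v)$, unless $v$ is leaving.
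\item \emph{Labels.} Suppose an active $v$ receives a new label, including its initial one. If $\lambda(v)<\tau+2$, commit its blob. Otherwise, if $\lambda(v)<\mu(v)$, make $\lambda(v)$ its offer.
\item \emph{Splits.} When a cluster with $p>k^2$ vertices is booked, first make dashed an arc that leaves at most $(2p+1)/3$ vertices on each side. Before doing so, set the offer of its head $v$ to $\mu(v)$.
\item \emph{Booking.} Let $x$ be the least offer of a cluster. If $x<\tau+2$, commit the blob holding it. Otherwise put $t_\ell(x):=\nxt_\ell(x)-2K^\ell$, and give the cluster the \emph{appointment} $(t_\ell(x),\ell)$ for the largest $\ell\ge0$ with $t_\ell(x)>\tau$.
\end{itemize}
An \emph{update} is a single change of an offer, an arc, a vertex, a pointer, or the size recorded at a top, made under these rules or in a merge. An update affects $O(1)$ clusters. The only other changes to the forest are the links and cuts of Section~\ref{sec:activate}. A cut removes a slack input, and a link makes a dashed arc solid. Every cluster that is changed or activated is rebooked when the current operation ends.

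The times $t_\ell(x)$ increase strictly as $\ell$ decreases, so an unchanged cluster passes through consecutive levels. A cluster with appointment $(t,\ell)$ has
\begin{equation}
t+K^\ell\le x<t+2K^\ell.
\label{eq:due}
\end{equation}

\begin{lemma}[Forest invariants]
\label{lem:forest}
The following hold.
\begin{itemize}
\item[(a)] Every active vertex has an input, and $\mu(v)$ never increases. Moreover
\[
\max\{d(v),\tau+1\}\le\mu(v)\le\min\{\lambda(v),K^L\}.
\]
In particular, (T1) holds.
\item[(b)] Commits made by the label and booking rules satisfy (T2). No such commit occurs in Step 3.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
A slack input does not attain $\mu(v)$, and any other input that is removed is replaced by the offer $\mu(v)$. Thus $v$ keeps an input and $\mu(v)$ does not increase. The label rule gives $\mu(v)\le\lambda(v)$. Offers are upper bounds on $d$ and arc lengths are upper bounds on distances, so $\mu(v)\ge d(v)$. Finally, a cluster with least offer $x$ has an appointment no later than $t_0(x)\le x-1$, and $x\le\mu(v)$ for all its vertices.

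{\bf Proof of Part (b).}
Such a blob has a vertex with $d(v)<\tau+2$, so Lemma~\ref{lem:blobs}-(a) gives (T2). After Step 1 all offers are at least $\tau+2$. New offers keep this property until $\tau$ advances, and Step 3 changes no labels.
\end{proof}

\subsection{Activations}
\label{sec:activate}

At an appointment, a cluster drops its distant branches and extends along its pointers. It stops when it can simplify the graph, when it is heavy enough to pay for the appointment, or when it reaches a vertex that will be committed well before its own offer. Algorithm~\ref{alg:activate} gives the details. All activations with the same appointment $(t,\ell)$ form a \emph{stage}.

\begin{algorithm}[ht]
\caption{Activation of a cluster $C$ at time $t$ and level $\ell\ge1$, with $H:=K^\ell$}
\label{alg:activate}
\begin{algorithmic}[1]
\Procedure{Activate}{$C,t,\ell$} \Comment{Lemma~\ref{lem:activate}}
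\Loop
\State Let $x$ be the least offer in $C$, held by $v_0$. Call the path from $v_0$ to the root the \emph{spine}.
\State {\bf (A1)} If the spine has an arc of rank at least $\ell-3$, commit the blob containing the tail of the first one and stop. If the root's blob has rank at least $\ell-3$, commit it and stop.
\State {\bf (A2)} While a leaf $z$ of $C$ has $\mu(z)+\dep(z)>t+3H$, make dashed a slack arc above $z$ and off the spine. Keep the part containing the root as $C$.
\State {\bf (A3)} If $C$ has weight at least $k$, stop.
\State {\bf (A4)} If the root arc has its head in $C$, perform a cycle step and stop.
\State {\bf (A5)} If there is no root arc, or if it is slack, stop. \Comment{Wait}
\State {\bf (A6)} Make the root arc solid, and let $C$ be the joined cluster. If the input that previously attained $\mu$ at its head is now slack, remove that input. \Comment{Link}
\EndLoop
\EndProcedure
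\end{algorithmic}
\end{algorithm}

In (A6), removing an input means deleting an offer or making an arc dashed. In (A4), the root arc closes a cycle of arcs, whose outer arcs give a cycle of pointers. Let $s$ be the largest rank of a blob on it. If all its blobs have rank $s$, the \emph{cycle step} merges them. Otherwise it chooses a blob of smaller rank whose successor has rank $s$, and raises the pointer of that blob to $s$.

\begin{lemma}[One activation]
\label{lem:activate}
The following hold in every iteration of Algorithm~\ref{alg:activate}.
\begin{itemize}
\item[(a)] A commit in (A1) satisfies (T2). If there is no commit, the spine and the root arc have total length at most $H/(8K)$.
\item[(b)] The arc required in (A2) exists and can be found by $O(\log k)$ steps of bisection.
\item[(c)] After (A2), every blob whose top is in $C$ has rank at most $\ell-2$, and its vertices satisfy $t\le d(v)\le t+4H$.
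\item[(d)] A cluster of weight less than $k$ has fewer than $2k$ vertices. Hence $|C|\le k^2+2k$, and a merge in (A4) is allowed by Definition~\ref{def:blobs}.
\end{itemize}
\end{lemma}
\begin{proof}
We begin with the last part, which the others use.

{\bf Proof of Part (d).}
Following inner arcs from a vertex of $C$, we reach either its top within $C$ or the root. So every vertex of $C$ is counted in the weight or lies in the root's blob. Booked clusters have at most $k^2$ vertices, and only clusters of weight less than $k$ are linked to them. The blobs on a cycle in (A4) have their tops in $C$, so their total size is less than $k$.

{\bf Proof of Part (a).}
Initially $x<t+2H$ by Eq.~\eqref{eq:due}. This remains true, since neither (A2) nor (A6) removes the offer at $v_0$ from $C$. Arcs of rank at most $\ell-4$ have length at most $K^{\ell-2}$. At most $2k^2$ of them have total length at most $2H/(kK)\le H/(8K)$. This proves the second claim. It also shows that a blob committed in (A1) has a vertex with $d(v)<t+3H$. Its rank $s$ is at least $\ell-3$, so $3H\le3K^{s+3}$, and Lemma~\ref{lem:blobs}-(a) gives (T2).

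{\bf Proof of Part (b).}
Put $f(v):=\min\{\mu(v)+\dep(v),t+3H\}$. Along the path from $z$ to the root, $f$ does not increase. It starts at $t+3H$ and ends at most at $x+H/(8K)\le t+5H/2$. Halve the path repeatedly, keeping the half on which $f$ drops more. After at most $\lg(2k^2)$ halvings we have an arc $a=(u,v)$ with
\[
\val(a)-\mu(v)\ge f(u)-f(v)\ge\frac{H}{4k^2}\ge\frac{4H}{K}.
\]
Since $f(v)<t+3H$, we have $\mu(v)-t<3H$, so $a$ is slack. On the spine, $\mu+\dep$ stays between $x$ and $x+H/(8K)$, so $a$ is off the spine.

{\bf Proof of Part (c).}
Every vertex of $C$ lies above a leaf, so $\mu(v)+\dep(v)\le t+3H$. Since $\mu(v)\ge t$, every solid arc has length at most $3H$ and thus rank at most $\ell-2$. This bounds the rank of each blob whose top is not the root, and (A1) bounds the rank of the root's blob. The upper bound on $d$ follows from Lemma~\ref{lem:blobs}-(a). The lower bound follows from Lemma~\ref{lem:settle}-(b), because $H$ divides $t$.
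\end{proof}

\subsection{Updates and certified clusters}
\label{sec:updates}

We now count operations. Every count applies to an arbitrary finite prefix of the run, so the bounds also prove termination. Let $\Lambda$ be the number of links and $U$ the number of updates. A cluster is \emph{certified} in a stage if an activation of that stage stops with it at (A3) and it is not changed again before the stage ends.

\begin{lemma}[Updates and certificates]
\label{lem:updates}
The following hold.
\begin{itemize}
\item[(a)] Each edge is raised by at most four cycle steps.
\item[(b)] $U=O(N+\Lambda/k)$.
\item[(c)] The number of certified clusters, summed over all stages, is $O(N)$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
Suppose a cycle step raises $e$ to rank $s$. Let $Z$ be the set of pointers on that cycle, and let $W$ be the union of its blobs. All edges of $Z$ have rank at most $s$. As long as $W$ is entirely active and $e$ is an exit, every blob meeting $W$ has an exit in $Z$. A raise gives an edge only the rank of its head. By induction, all these blobs and all edges of $Z$ therefore keep rank at most $s$. We conclude that
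\begin{equation}
\text{$e$ is not raised again before a blob of rank at most $s$ that meets $W$ is committed.}
\label{eq:break}
\end{equation}

First, $e$ is raised by at most two cycle steps at any one time. Indeed, after a raise to $s$, a second raise at the same time needs a commit as in Eq.~\eqref{eq:break}. By Lemma~\ref{lem:forest}-(b), it is made by (A1), at a level at most $s+3$. Levels do not increase within Step 3, so Lemma~\ref{lem:activate}-(c) limits further raises at this time to rank $s+1$.

Now let $s$ be the rank given to $e$ by its first cycle step, and let the commit in Eq.~\eqref{eq:break} occur at time $\tau_0$. The set $W$ has fewer than $k$ vertices and is strongly connected by edges lighter than $K^{s+1}$. By (T2), the tail of $e$ has distance at most $\tau_0+5K^{s+3}$. By Lemma~\ref{lem:activate}-(c), every later cycle step that raises $e$ occurs at a time in $[\tau_0,\tau_0+5K^{s+3}]$. Stages of level at most $s+3$ can raise $e$ only to $s+1$, hence once. Stages of higher level occur at multiples of $K^{s+4}$, and the interval contains at most one such time. They add at most two raises.

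{\bf Proof of Part (b).}
Each edge is relaxed once, is raised at most once by a commit, and stops being an exit at most once. Each vertex is committed once, and all merges together join $O(N)$ blobs. With Part (a), this accounts for $O(N)$ updates other than splits.

For splits, consider $\sum_C\max\{0,|C|-k^2/2\}$. Only a link increases this sum, by less than $2k$. A split decreases it by at least $k^2/4$. So there are at most $8\Lambda/k$ splits.

{\bf Proof of Part (c).}
Charge a certified cluster equally to the at least $k$ vertices counted in its weight. These sets are disjoint within a stage. By Lemma~\ref{lem:activate}-(c), a vertex $v$ is charged in stage $(t,\ell)$ only if $t$ is a multiple of $K^\ell$ in $[d(v)-4K^\ell,d(v)]$. This happens in at most five stages per level, and there are at most $L\le k$ levels.
\end{proof}

\subsection{Counting links}
\label{sec:links}

The same arc may be linked and cut many times. The reason that this is affordable is that a long sequence of links replaces arcs that were slack by a small margin with arcs that are slack by a larger one. For a slack arc $a=(u,v)$, define its \emph{gap}
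\[
g(a):=\lg\frac{\val(a)-\tau}{\mu(v)-\tau}.
\]
Put $\varepsilon:=\lg(1+1/K)$, $\Gamma:=(L+3)\lg K$, and $A:=\lg(\Gamma/\varepsilon)=O(\log k)$. Then $\varepsilon\le g(a)\le\Gamma$ by Lemma~\ref{lem:forest}-(a). As long as $\val(a)$ does not change, $a$ stays slack and its gap does not decrease.

\begin{definition}[Hot and cold arcs]
For the analysis, every dashed arc is \emph{hot} or \emph{cold}. The initial arcs are hot. An arc becomes hot when an update creates it, makes it dashed, or lowers its value. An arc made dashed in (A2) or (A6) is cold. When an activation that made a link stops, and before any commit or cycle step that it makes, its root arc becomes cold if it is slack and hot otherwise.

A \emph{run} is a maximal sequence of consecutive links of one activation in which the first arc is hot and the others are cold.
\end{definition}

Every cold arc is slack, except possibly the root arc of the cluster being activated, after a link has lowered its value. In particular, the first link of an activation uses a hot arc, so the runs partition the links.

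\begin{lemma}[Link bound]
\label{lem:links}
The following hold.
\begin{itemize}
\item[(a)] There are $O(N+U)$ runs.
\item[(b)] $\Lambda=O(N\log k)$ and $U=O(N)$. There are $O(N)$ cuts in (A2).
\item[(c)] There are $O(N\log k)$ activations.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
It suffices to count the times that an arc becomes hot. The initial arcs, the updates, and the activations that stop at (A1) or (A4) account for $O(N+U)$ of them. The remaining arcs become hot when an activation stops at (A3).

Call such an arc \emph{lasting} if it stays hot until the end of that stage. At that moment, its cluster is either certified or was last changed by an update, because a stop at (A5) would have made the arc cold. By Lemma~\ref{lem:updates}-(c), there are $O(N+U)$ lasting arcs.

Each arc that is not lasting comes from its own activation with a link. The cluster activated there had not changed since the stage began, since otherwise it would have been rebooked for a later time. Its first link therefore consumed an arc that was already hot before the stage. We have counted all such arcs above.

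{\bf Proof of Part (b).}
We use the potential
\[
\Phi:=\sum_{a\text{ cold}}\lg\frac{\Gamma}{g(a)}\ge0.
\]
While an activation lowers the value of a cold root arc, we keep its earlier term until the arc is linked or reclassified. A cut in (A2) adds at most $A$ to $\Phi$. Apart from these cuts and the runs, nothing increases $\Phi$.

\paragraph{Step 1: Follow One Run.}
Let a run at time $t$ link the arcs $a_1,\dots,a_j$. Just before link $i$, let $x_i$ be the value of $a_i$ and let $p_i$ be the value of $\mu$ at its head. Put
\[
\gamma_i:=\lg\frac{p_i-t}{x_i-t}\le\Gamma.
\]
Fix $i<j$. Just before link $i$, the cold arc $a_{i+1}$ is slack. Let $q$ be its value and $g_{i+1}$ its gap at that moment. Let $h$ be the length of the path from the head of $a_i$ to the head of $a_{i+1}$. Then $q\le p_i+h$. Link $i$ makes $a_{i+1}$ non-slack, so it lowers its value to $x_{i+1}=x_i+h<q$. In particular $\gamma_i>0$. We have
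\begin{equation}
\gamma_{i+1}\le\lg\frac{q-t}{x_{i+1}-t}-g_{i+1}\le\lg\frac{p_i+h-t}{x_i+h-t}-g_{i+1}\le\gamma_i-g_{i+1}.
\label{eq:gaps}
\end{equation}
The first step holds because $\mu$ at the head of $a_{i+1}$ has not increased. The second uses $q\le p_i+h$. The third uses $p_i>x_i$ and $h\ge0$.

Since $g_{i+1}\ge\varepsilon$ and $\gamma_{j-1}>0$, Eq.~\eqref{eq:gaps} gives $\gamma_i\ge\varepsilon$ for $i\le j-2$. For these $i$, the input displaced by $a_i$ is slack and (A6) removes it. This creates at most one cold arc, whose gap is $\gamma_i$.

For $2\le i\le j-2$, put $\rho_i:=\gamma_{i-1}/\gamma_i>1$. Link $i$ removes a cold arc of gap $g_i\le\gamma_{i-1}-\gamma_i$, so it changes $\Phi$ by at most
\[
\lg\frac{\Gamma}{\gamma_i}-\lg\frac{\Gamma}{\gamma_{i-1}-\gamma_i}=\lg(\rho_i-1)\le2\lg\rho_i-2,
\]
where the last step is the inequality $4(\rho-1)\le\rho^2$. The product of these $\rho_i$ is at most $\Gamma/\varepsilon$. The first link, the last two links, and the final reclassification add at most $A$ each. Hence a run of $j$ links changes $\Phi$ by at most $6A+6-2j$.

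\paragraph{Step 2: Count the Cuts in (A2).}
The total number of inputs, minus the number of active vertices, starts at zero and is never negative. A cut in (A2) lowers it by one. An update raises it by $O(1)$. A link raises it only if (A6) removes nothing, and by Step 1 this happens at most twice per run. By Part (a), there are $O(N+U)$ cuts in (A2).

\paragraph{Step 3: Combine the Counts.}
The potential starts at zero, so Steps 1 and 2, Part (a), and Lemma~\ref{lem:updates}-(b) give
\[
2\Lambda=O(A(N+U))=O(AN+A\Lambda/k).
\]
Since $A=O(\log k)$ and $k_0$ is large, the last term is absorbed on the left. Thus $\Lambda=O(N\log k)$ and $U=O(N)$.

{\bf Proof of Part (c).}
Activations that make a link, a cut, or an update have been counted. Suppose another activation stops at (A3). Its cluster is certified or is changed later in the stage, so there are $O(N+\Lambda)$ of these. The remaining activations wait at (A5). They have $\ell\ge4$, as otherwise (A1) would commit. We show that an unchanged cluster waits at most twice in a row, which bounds the waits by $O(N+\Lambda)$ as well.

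Suppose first that there is no root arc. Then the root is a top whose pointer enters a committed vertex $v$. The commit raised that pointer, so $s(v)\le\ell-4$. By (T2), $\nxt_{s(v)}(d(v))\le t+5K^{\ell-1}$. By Eq.~\eqref{eq:due}, the next appointment is later than $x-2K^{\ell-1}\ge t+5K^{\ell-1}$. By Lemma~\ref{lem:settle}-(b), $v$ is settled before that stage, and this changes the pointer.

Suppose now that the root arc $a$ is slack, with head $v$. Eq.~\eqref{eq:due} and Lemma~\ref{lem:activate}-(a) give $t+H\le\val(a)\le x+H/(8K)$. Therefore
\[
\mu(v)\le\val(a)-\frac{H}{K+1}\le x-\frac{H}{2K}\le x-2K^{\ell-2}<t_{\ell-2}(x).
\]
By Lemma~\ref{lem:forest}-(a), $v$ is committed before time $t_{\ell-2}(x)$, and this deletes the root arc.
\end{proof}

\subsection{Implementation}
\label{sec:implement}

Every structure in which reals are compared has size polynomial in $k$. This is what makes each operation cheap.

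\begin{lemma}[One-scale solver]
\label{lem:onescale}
A one-scale instance with $M$ edges can be solved deterministically in $O(M(\log\log n)^2)$ time.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:settle}-(a) gives correctness. While a vertex is unsettled, the proof of that lemma finds an active vertex or a queued batch, so the main loop always has a next event. Processing a batch settles a vertex, and each rebooking in Step 1 commits a blob. It remains to bound the costs of the operations.

\paragraph{Blobs and Batches.}
A blob stores its fewer than $2k$ exits in a balanced tree ordered by rank. Merging the smaller blob into the larger costs $O(\log^2k)$ per vertex in total. A blob keeps a list of its batches, which are concatenated when its rank increases. There are $O(N)$ stamps. A committed batch keeps its labels in a heap of size less than $k$.

\paragraph{Clusters.}
We store the Euler tour of each cluster in a balanced tree~\cite{hk99}. The two symbols of a non-root vertex carry the length of its arc with opposite signs, so $\dep$ is a prefix sum. In the same way we store the depth in arcs, and the sum of the integers $K^s$ over outer arcs of rank $s$. Each node of the balanced tree records, for its part of the tour, these sums, the least depth in arcs, the size, the weight, the least offer, the minimum of offer plus prefix sum, and the maximum of the same quantity over leaves.

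A subtree is an interval of the tour. Hence $O(\log k)$ time suffices for a link, a cut, an update, a subtree size, an ancestor at a given depth, or the value $\mu(v)+\dep(v)$. The tests in (A1)--(A6) have the same cost. In particular, the spine has an arc of rank at least $\ell-3$ exactly when $\dep(v_0)\ge K^{\ell-1}$, and a slackness test uses $O(\log k)$ doublings.

Four tasks use $O(1)$ binary searches along a path and so take $O(\log^2k)$ time.
\begin{itemize}
\item The arc in (A1) is the first at which the length from $v_0$ reaches $K^{\ell-1}$.
\item The arc in (A2) is found as in Lemma~\ref{lem:activate}-(b).
\item A path has fewer than $K$ arcs, so the base-$K$ digits of its integer sum count its outer arcs of each rank. This finds the largest rank on a cycle, a blob of smaller rank, the next blob of the largest rank, and the predecessor of that blob.
\item The centroid of a cluster is an ancestor of the middle symbol of its tour. One of the at most three arcs at the centroid is a valid split.
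\end{itemize}
By Lemma~\ref{lem:links}-(b), these tasks occur $O(N)$ times.

\paragraph{Times.}
All event times are integers of size $n^{O(1)}$. A key of rank $\ell$ or an appointment of level $\ell$ has a time that is a multiple of $K^\ell$ within $K^{\ell+4}$ of $\tau$. So only $k^{O(1)}$ pairs of a time and a level are in use at once. We keep them in a balanced tree, with a list of events for each. The batches with the time and rank being processed are held in one van Emde Boas queue, indexed by stamp.

We tabulate the reals $2^i\theta$ for $i\le(L+5)\lg K$, at cost $O(\log n)=O(M)$. We keep the leading partial sums of the binary expansion of $\tau$ on a stack, both as integers and as reals. When $\tau$ advances to an event of level $\ell$, its bits above position $(\ell+4)\lg K$ are unchanged or incremented once, and its bits below position $\ell\lg K$ become zero. This needs $O(\log k)$ pushes, which pay for the pops.

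A binary search on the stack gives the last multiple of $K^\ell$ that is at most $\tau$, as a real. From it, $O(\log k)$ additions and comparisons compute $\nxt_\ell(x)$ for any $x$ within $K^{\ell+O(1)}$ of $\tau$. To book an offer $x$, we first locate $x-\tau$ among the powers of $K$, which leaves $O(1)$ candidate levels. Thus queueing and booking take $O(\log k)$ time.

\paragraph{Total.}
By Lemma~\ref{lem:links}, there are $O(N\log k)$ operations of cost $O(\log k)$ and $O(N)$ operations of cost $O(\log^2k)$. Finally, $N=2M$ and $\log k=O(\log\log n)$.
\end{proof}

\subsection{Weight classes and the component tree}
\label{sec:tree}

We return to the input graph $G$, whose weights are arbitrary. Let $P$ be the power of two with $n<P\le2n$. The preprocessing groups the weights into classes and records when each strong component appears.

\begin{definition}[Classes and component tree]
\label{def:tree}
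A \emph{classification} partitions $E$ into the zero-weight class $E_0$ and classes $E_1,\dots,E_q$ of increasing positive weights. The least weight $a_i$ and the largest weight $b_i$ of $E_i$ must satisfy
\begin{equation}
b_i\le P^2a_i,\qquad a_{i+1}>\max\{b_i,Pa_i\}.
\label{eq:classes}
\end{equation}
Put $b_0:=0$ and $G_i:=(V,E_0\cup\dots\cup E_i)$. The \emph{component tree} is the forest of all strong components of $G_0,\dots,G_q$, ordered by inclusion. The \emph{class} of a node is the least $i$ for which it is a strong component of $G_i$. The \emph{cycle class} $c(e)$ is the least $i$ for which the ends of $e$ are strongly connected in $G_i$, or $q+1$ if there is none.
\end{definition}

\begin{lemma}[Preprocessing]
\label{lem:tree}
In $O(n+m\log\sigma)$ time we can compute
\begin{itemize}
\item[(a)] a classification with $q\le\sigma$, and
\item[(b)] its component tree and all cycle classes.
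\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
Split the positive weights into those below, equal to, and above the median. Recurse on each piece whose maximum exceeds $P$ times its minimum. The range of such a piece contains the right endpoint of one of the $\sigma$ covering intervals. So at most $\sigma$ pieces are split at depth $h$, each of size at most $m/2^h$, and the splitting costs $O(m\log\sigma)$. There are $O(\min\{m,\sigma\log m\})$ pieces, and testing one takes $O(\log n)$ doublings. This is $O(n+m\log\sigma)$ in total.

Now scan the final pieces in order, and start a new class at the first piece whose minimum exceeds $P$ times the minimum of the current class. This gives Eq.~\eqref{eq:classes}. No covering interval contains two of the $a_i$, so $q\le\sigma$.

{\bf Proof of Part (b).}
We use Tarjan's recursion~\cite{tar83} on the range $0,\dots,q+1$. A call receives the edges whose cycle class is in its range, with all components of lower class contracted. For the middle index $h$, it computes the strong components formed by those of its edges that lie in $G_h$. Edges inside a component go to the lower half of the range. The other edges go to the upper half, with these components contracted. The lower half runs first, and a call with a single index at most $q$ creates the nodes of that class. Each of the $O(\log\sigma)$ levels takes $O(m)$ time.
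\end{proof}

We discard every edge with $c(e)\le q$ and $w(e)>Pb_{c(e)}$, because a shorter path joins its ends. Every other edge with $1\le c(e)\le q$ is \emph{stored} at the lowest node containing both ends. The children of a node are strongly connected by the edges stored at it. The vertices in a leaf are strongly connected at weight zero, so they have the same distance from any source.

For each $i\ge1$, we also compute $Pb_{i-1}$ and the least $j=j(i)\ge1$ with $P^4a_j\ge a_i$. This takes $O(q\log n)$ time, which is within the bound of Lemma~\ref{lem:tree}. The function $j(i)$ is nondecreasing, and Eq.~\eqref{eq:classes} gives
\begin{equation}
i-3\le j\le i,\qquad nPb_{j-1}<a_i.
\label{eq:window}
\end{equation}

\subsection{Reduction to one scale}
\label{sec:reduce}

We solve a strong component from its heaviest class downward. Contracting the light components gives a one-scale instance whose distances are only slightly too small. They are accurate enough to delete an edge from every cycle that uses the heaviest class.

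Fix a source, and let $d$ denote the distances from it. Each vertex has a \emph{key}, which is $0$ at the source and initially infinite elsewhere. To \emph{finish} a leaf, we output its least key as the distance of all its vertices and relax their outgoing edges. The key of a node is the least key of its vertices.

A \emph{task} $(\mathcal X,F)$ is a set $\mathcal X$ of disjoint nodes, called members, and a set $F$ of stored edges that join distinct members and make them strongly connected. It is \emph{ready} if its vertices are reachable from the source, every tight edge between distinct members is in $F$, and every tight edge entering the task has a finished tail. We call Algorithm~\ref{alg:solve} on $(\{X\},\varnothing)$ for each reachable root $X$ of the component tree, in topological order. Each of these tasks is ready when it is called.

\begin{algorithm}[ht]
\caption{Solving a task}
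\label{alg:solve}
\begin{algorithmic}[1]
\Procedure{Solve}{$\mathcal X,F$} \Comment{Lemma~\ref{lem:solve}}
\If{$\mathcal X$ is a single leaf} finish it and \Return \EndIf
\State $i\gets$ the largest class of a member or cycle class of an edge in $F$; $j\gets j(i)$.
\State While a member has class at least $j$, replace it by its children and add its stored edges to $F$.
\State Contract the members, use their keys as initial labels, and compute distances $\tilde d$ by Lemma~\ref{lem:onescale} with unit $a_j$.
\State Delete each $e\in F$, from member $X$ to member $Y$, with $\tilde d(X)+w(e)>\tilde d(Y)+Pb_{j-1}$.
\State Call \textsc{Solve} on the strong components of $(\mathcal X,F)$ in topological order.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Solving a task]
\label{lem:solve}
Consider the calls of Algorithm~\ref{alg:solve} described above.
\begin{itemize}
\item[(a)] Every contracted graph is a one-scale instance.
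\item[(b)] Every task is ready when it is called, and every output distance is exact.
\item[(c)] The index $i$ strictly decreases in the recursion, and every edge occurs in at most four one-scale instances.
\end{itemize}
\end{lemma}
\begin{proof}
We argue by induction along the execution. In a ready task, a shortest path to any vertex has a suffix inside the task that starts at a vertex with an exact key. Every finite key is the length of a walk from the source. In particular, finishing a leaf outputs exact distances.

{\bf Proof of Part (a).}
Replacing a member by its children preserves strong connectivity and readiness. Since $j$ does not increase in the recursion, all members are afterward strong components of $G_{j-1}$. Edges lighter than $a_j$ lie in $G_{j-1}$, so they form no cycle on the members. Every edge of $F$ has weight at most
\[
Pb_i\le P^3a_i\le P^7a_j\le n^{14}a_j.
\]
Some key is finite by readiness. The set $F$ is nonempty, because $i$ is attained by one of its edges or by a member that was replaced.

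{\bf Proof of Part (b).}
For every vertex $v$ of a member $X$, we have
\[
\tilde d(X)\le d(v)\le\tilde d(X)+Pb_{j-1}.
\]
The first inequality follows by contracting the suffix of a shortest path. For the second, take a simple shortest path to $X$ in the contracted graph, and cross each member on it by a simple path in $G_{j-1}$. This adds fewer than $n$ edges, each of weight at most $b_{j-1}$.

A tight edge $e=(u,v)$ from $X$ to $Y$ therefore satisfies
\[
\tilde d(X)+w(e)\le d(u)+w(e)=d(v)\le\tilde d(Y)+Pb_{j-1},
\]
so it is not deleted. The topological order then makes each new task ready.

{\bf Proof of Part (c).}
Sum the inequalities $\tilde d(X)+w(e)\le\tilde d(Y)+Pb_{j-1}$ around a simple cycle of surviving edges. The cycle has weight at most $nPb_{j-1}$, which is less than $a_i$ by Eq.~\eqref{eq:window}. So its edges lie in $G_{i-1}$. Its members are strongly connected in $G_{j-1}\subseteq G_{i-1}$. Hence all edges and members of a new task have cycle class or class at most $i-1$.

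An edge of a one-scale instance joins distinct strong components of $G_{j-1}$, so $i-3\le j\le c(e)\le i$. The instances containing it lie on one branch of the recursion and have distinct indices $i$.
\end{proof}

The main result now follows by adding the costs of the instances.

\begin{theorem}[Formal version of Theorem~\ref{thm:informal}]
\label{thm:formal}
Let $G$ be a directed graph with $n$ vertices, $m$ edges, and nonnegative real weights, whose positive weights are covered by $\sigma$ intervals of the form $[a,na]$. In the comparison-addition model, $G$ can be preprocessed deterministically in $O(n+m\log\sigma)$ time. Afterward, the exact distances from any given source can be computed deterministically in $O(n+m(\log\log n)^2)$ time.
\end{theorem}
\begin{proof}
The preprocessing is that of Section~\ref{sec:tree}. Given a source, find the reachable vertices in $O(n+m)$ time, output infinity for the others, and run Algorithm~\ref{alg:solve} on the reachable roots. The distances are exact by Lemma~\ref{lem:solve}-(b).

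By Lemma~\ref{lem:solve}-(c), the one-scale instances have $O(m)$ edges in total. They are strongly connected, so they also have $O(m)$ vertices in total. By Lemma~\ref{lem:onescale}, solving them takes $O(m(\log\log n)^2)$ time. The deletions and strong component computations take $O(m)$ time.

To maintain the keys of members, list the at most $m+1$ reachable vertices so that every node is an interval, and use the split-findmin structure. Replacing a node by its children splits its interval, and a relaxation decreases a key. There are $O(m)$ operations, which take $O(m\alpha(m))$ time. This is within the stated bound.
\end{proof}

\section*{AI Disclosure}
This paper was written by an AI system. Its proofs have not been checked by a human referee.

\end{document}
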